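\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\mm}{\mathfrak m}
\newcommand{\QN}{\Q(\mu_{N^\infty})}
\newcommand{\Xns}{X_{\mathrm{ns}}^+(\ell)}
\newcommand{\uo}{\underline{\omega}}
\newcommand{\Nv}{\mathrm{N}v}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{tm}{Theorem}[section]
\newtheorem{proposition}[tm]{Proposition}
\newtheorem{lemma}[tm]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title[Elliptic curves defined over cyclotomic towers]{Torsion and Galois images of elliptic curves defined over cyclotomic towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

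\begin{document}

\begin{abstract}
We prove an analogue of Kummer's regularity criterion for the torsion of elliptic curves over an arbitrary abelian number field. We deduce that, for every $N$ and for all primes $\ell$ outside a set of density zero, no elliptic curve defined over $\QN$ has a point of order $\ell$. We also show that, for $\ell\equiv1\pmod 4$ outside a set of arbitrarily small density, the non-split Cartan case of Serre's uniformity question over $\QN$ reduces to the same question over a single number field.
\end{abstract}
\maketitle

\section{Introduction}

For a positive integer $N$, let $\QN$ be the field generated by the roots of unity whose order divides a power of $N$. It is the largest abelian extension of $\Q$ unramified at the primes not dividing $N$, and it contains the $\Z_p$-extension of $\Q$ for every $p\mid N$.

Each elliptic curve over $\QN$ has finite torsion subgroup by a theorem of Ribet \cite{ribet}. For curves defined over $\Q$, the groups that occur were found by Chou, Daniels, Krijan and Najman \cite{cdkn} over the $\Z_p$-extensions and by Chou \cite{chou} over $\Q^{\mathrm{ab}}$; see \cite{oy,xy} for recent work in this direction. These classifications rest on what is known about Galois representations of elliptic curves over $\Q$.

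In this paper we treat all elliptic curves defined over $\QN$. Their fields of definition have unbounded degree, so Merel's theorem \cite{merel} excludes no prime. Its proofs \cite{merel,yap} begin by using the Hasse bound at a prime of small norm to force bad reduction. If $N$ has two prime factors, then $\QN$ has no finite residue field at all, so this first step is unavailable.

We work instead with special values of two fixed modular forms of level one, $\Delta_{12}=\Delta$ and $\Delta_{18}=\Delta E_6$. By Manin's theorem \cite{manin}, the numbers $2\pi i\int_0^{i\infty}\Delta_w(z)z^n\,dz$ with $0\le n\le w-2$ generate a group $\Z\Omega_w^+\oplus\Z\Omega_w^-$, where $\Omega^+_w$ is real and $\Omega_w^-$ is imaginary. For a primitive Dirichlet character $\chi$ of conductor $m$ and sign $\pm$, put
\[
\lambda_{12}(\chi)=\frac{\tau(\bar\chi)L(\Delta_{12},\chi,1)}{\Omega_{12}^\pm},\qquad
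\lambda_{18}(\chi)=\frac{8!\,m^8\,\tau(\bar\chi)L(\Delta_{18},\chi,9)}{(2\pi)^8\,\Omega_{18}^\pm},
\]
where $\tau$ denotes the Gauss sum. Both lie in $\Z[\chi]$. The first is never zero, by the functional equation and the Euler product.

We prove four theorems. The first two concern torsion.

\begin{tm}\label{criterion}
Let $K$ be an abelian number field with discriminant $d_K$ and maximal real subfield $K^+$. Let $\ell\geq13$ be a prime, $\ell\neq691$. If some elliptic curve over $K$ has a $K$-rational point of order $\ell$, then $\ell$ divides one of the nonzero integers
\[
\prod_\chi\lambda_{12}(\chi),\qquad \text{the numerator of }\zeta_{K^+}(-1),\qquad \prod_{v\mid 2d_K}(\Nv^3-\Nv).
\]
Here $\chi$ runs over the characters of $\Gal(K/\Q)$, and $v$ over primes of $K$.
\end{tm}

\begin{tm}\label{tower}
Let $N\geq1$ and $\varepsilon>0$. The number of primes $\ell\le X$ for which some elliptic curve over $\QN$ has a $\QN$-rational point of order $\ell$ is $O_{N,\varepsilon}(X^{1/2+\varepsilon})$.
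\end{tm}

The other two concern the case of Serre's uniformity question that is still open over $\Q$. We say that $E/K$ is \emph{non-split at $\ell$} if the image of $\Gal(\overline K/K)$ in $\GL(E[\ell])$ lies in the normalizer of a non-split Cartan subgroup.

\begin{tm}\label{nscriterion}
Let $\ell\geq29$ be a prime with $\ell\equiv1\pmod4$, and let $K$ be an abelian number field unramified at $\ell$. Let $\Sigma$ be a subgroup of the decomposition group of $\ell$ in $\Gal(K/\Q)$. Suppose that $\lambda_{18}(\chi)$ has norm prime to $\ell$ for every character $\chi$ of $\Gal(K/\Q)$ that is nontrivial on $\Sigma$. If $E/K$ is non-split at $\ell$, then $j(E)$ has at most $18$ conjugates under $\Sigma$.
\end{tm}

\begin{tm}\label{nstower}
Let $N\geq1$, and let $\ell$ range over the primes congruent to $1$ modulo $4$.
\begin{enumerate}
\item There is a constant $B_N$ such that the following holds for all but $O_{N,\varepsilon}(X^{1/2+\varepsilon})$ of the primes $\ell\le X$: if $E/\QN$ is non-split at $\ell$, then $\ell$ has residue degree at most $B_N$ in $\Q(j(E))$.
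\item For every $\delta>0$ there is a number field $K_\delta\subset\QN$ such that the following holds for all $\ell$ outside a set of upper density at most $\delta$: if $E/\QN$ is non-split at $\ell$, then $j(E)\in K_\delta$.
\end{enumerate}
\end{tm}

\begin{remark}
None of the exceptional sets depends on $E$. We expect the set in Theorem \ref{tower} to be finite, but we do not prove this. The situation resembles that of the primes dividing class numbers in a $\Z_p$-extension of $\Q$, studied by Horie \cite{horie}. Theorem \ref{nstower} says nothing about curves with $j(E)\in K_\delta$. The condition $\ell\equiv1\pmod4$ is there because $\Delta_{18}$ vanishes at $j=1728$, which is supersingular when $\ell\equiv3\pmod4$.
\end{remark}

The proof of Theorem \ref{criterion} follows the outline of Mazur's first proof of his theorem \cite[Ch.\ III, \S5]{mazur1}, which ends with Herbrand's theorem. It also uses the formal immersion argument of \cite{mazur2}. Criteria for particular fields were given by Kamienny \cite{kamienny}, Merel \cite{merel2}, and Bruin and Najman \cite{bn}, and Kato's theorem is already applied to torsion in \cite{merel2}. We replace the Eisenstein quotient by a quotient congruent to $\Delta$, so that the relevant $L$-values do not depend on $\ell$. We also show that Mazur's unramified extension is generated by the root of a unit, which removes the part of the class group that Herbrand's theorem does not control. For Theorem \ref{nscriterion} we construct an abelian integral on $\Xns$ that has degree $9$ on a supersingular disc, whatever the value of $\ell$.

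\section{Notation and auxiliary results}

We use the following notation.
\begin{itemize}
\item We fix an isomorphism $\C\simeq\C_\ell$. Congruences between algebraic numbers are taken modulo the maximal ideal of $\C_\ell$, and $v_\ell(\ell)=1$.
\item $\omega$ denotes both the Teichm\"uller character modulo $\ell$ and the mod $\ell$ cyclotomic character.
\item $X_1(\ell)$ classifies pairs $(E,P)$ with $P$ of order $\ell$. The curve $\Xns$ classifies pairs $(E,\mathcal C)$ with $\mathcal C\subset\GL(E[\ell])$ a non-split Cartan subgroup.
\item $A_f$ is the abelian variety over $\Q$ attached to a newform $f$ of weight $2$.
\item A newform $f\in S_2(\Gamma_1(\ell))$ \emph{belongs to} $\Delta_w$ if it has character $\omega^{w-2}$ and $a_n(f)\equiv a_n(\Delta_w)$ for all $n$.
\end{itemize}

We first state the known results on which the proofs depend.

\begin{tm}[{Shimura \cite{shimura}, Kato \cite[Corollary 14.3]{kato}}]\label{kato}
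Let $f$ be a newform of weight $2$. If $L(f,\chi,1)=0$, then $L(f^\sigma,\chi^\sigma,1)=0$ for every automorphism $\sigma$ of $\C$.

Let $K$ be an abelian number field and $\Sigma\subseteq\Gal(K/\Q)$ a subgroup. If $L(f,\chi,1)\ne0$ for all characters $\chi$ of $\Gal(K/\Q)$ that are nontrivial on $\Sigma$, then $\Sigma$ acts trivially on $A_f(K)\otimes\Q$. If $L(f,\chi,1)\neq0$ for all characters of $\Gal(K/\Q)$, then $A_f(K)$ is finite.
\end{tm}

The mod $\ell$ representation of $\Delta_w$ is irreducible, and $w<\ell$, in the following two cases \cite{sd}:
\begin{equation}\label{range}
w=12,\ \ell\geq13,\ \ell\neq691;\qquad\quad w=18,\ \ell\geq19,\ \ell\neq43867.
\end{equation}
Note that $43867\equiv3\pmod4$.

\begin{tm}[{Edixhoven \cite[Theorem 9.2]{edixhoven}}]\label{multone}
Assume \eqref{range}. Let $\TT$ be the ring generated by all the operators $T_n$ and $\langle d\rangle$ on $S_2(\Gamma_1(\ell))$. The ideal $\mm$ generated by $\ell$, the $T_n-a_n(\Delta_w)$ and the $\langle d\rangle-d^{w-2}$ is maximal, and $J_1(\ell)[\mm]$ has dimension $2$ over $\F_\ell$. In particular, some newform belongs to $\Delta_w$.
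\end{tm}

\begin{tm}[{Chen \cite{chen}, de Smit and Edixhoven \cite{dse}}]\label{chen}
The Jacobian of $\Xns$ is isogenous over $\Q$ to the new part of the Jacobian of $X_0^+(\ell^2)$, compatibly with the $T_n$ for $\ell\nmid n$.
\end{tm}

\begin{tm}[{Herbrand; see \cite[Theorem 6.10, Corollary 5.13]{washington}}]\label{herbrand}
Let $\ell\geq5$, and let $K$ be an abelian field whose degree and discriminant are prime to $\ell$. Let $\chi$ be an even character of $\Gal(K/\Q)$. If $(\chi\omega)^{-1}$ occurs in $\mathrm{Cl}(K(\mu_\ell))\otimes\overline\F_\ell$, then $B_{2,\chi}\equiv0$.
\end{tm}

Indeed, by Stickelberger's theorem this part of the class group is killed by $B_{1,\chi\omega}$, and $B_{1,\chi\omega}\equiv B_{2,\chi}/2$.

\begin{lemma}[{See \cite[\S3]{krzb}}]\label{integral}
Let $C$ be a smooth projective curve over $\C_p$, let $A$ be a quotient of its Jacobian, and let $\eta$ be a differential on $C$ that comes from $A$. Let $\iota$ be a morphism from an open disc to $C$, and let $\Phi$ be a power series with $d\Phi=\iota^*\eta$. If $\iota(u)-\iota(u')$ has finite order in $A$, then $\Phi(u)=\Phi(u')$.
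\end{lemma}

This holds because the disc maps into one coset of the formal group of $A$, on which the logarithm is a convergent power series.

We now transfer $L$-values from level one to weight two. The change of weight for modular symbols goes back to Ash and Stevens \cite{as}.

\begin{proposition}\label{transfer}
We have $\lambda_w(\chi)\in\Z[\chi]$ and $\lambda_w(\chi)^\sigma=\lambda_w(\chi^\sigma)$. Assume \eqref{range}, let $\chi$ have conductor prime to $\ell$, and suppose that $\lambda_w(\chi)\not\equiv0$. Then every newform $f$ belonging to $\Delta_w$ satisfies
\[
L(f,\chi,1)\neq0\quad\text{if }w=12,\qquad L(f\otimes\omega^{-8},\chi,1)\neq0\quad\text{if }w=18.
\]
\end{proposition}

\begin{proof}
Put $r=w-2$. Put $k=0$ if $w=12$ and $k=8$ if $w=18$. For cusps $\alpha,\beta$ and $P\in\Z[z]$ of degree at most $r$, continued fractions show that
\[
2\pi i\int_\alpha^\beta\Delta_w(z)P(z)\,dz=I^+(\alpha,\beta;P)\,\Omega^+_w+I^-(\alpha,\beta;P)\,\Omega^-_w
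\]
with integers $I^\pm(\alpha,\beta;P)$. Let $\chi$ have conductor $m$ and sign $\pm$. The Mellin transform gives
\begin{equation}\label{birch}
\lambda_w(\chi)=-\sum_{a\bmod m}\bar\chi(a)\,I^\pm\big(a/m,\infty;(mz-a)^k\big),
\end{equation}
which proves the first assertion.

Let $\mathcal M=H_1(X_1(\ell),\text{cusps};\Z_\ell)$ be the module of modular symbols. Let $\mathcal M^\pm$ be the eigenspaces of $\{\alpha,\beta\}\mapsto\{-\alpha,-\beta\}$. If $\gamma\in\SL_2(\Z)$ has bottom row $(c,d)$, then
\[
I^\pm(\gamma\alpha,\gamma\beta;1)=I^\pm\big(\alpha,\beta;(cz+d)^r\big).
\]
Hence $\phi\{\alpha,\beta\}=I^\pm(\alpha,\beta;1)\bmod\ell$ defines a functional on $\mathcal M$ with $\phi\circ\langle d\rangle=d^r\phi$. The usual formula for $T_p$ gives $\phi\circ T_p=a_p(\Delta_w)\phi$ for every prime $p$. This includes $p=\ell$, where the missing term is divisible by $\ell^r$.

Since $\mm$ is not Eisenstein, $\mathcal M_\mm=H_1(X_1(\ell),\Z_\ell)_\mm$. By Theorem \ref{multone} and duality, $\mathcal M^\pm_\mm/\mm$ has dimension one. So any $\Theta\in\mathcal M^\pm\otimes\Z_\ell[\chi]$ with $\phi(\Theta)\neq0$ generates $\mathcal M_\mm^\pm\otimes\Z_\ell[\chi]$ over $\TT_\mm\otimes\Z_\ell[\chi]$. Integration against $f$ is a nonzero Hecke eigenfunctional on this module. Therefore
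\begin{equation}\label{implies}
\phi(\Theta)\neq0\quad\Longrightarrow\quad\int_\Theta f(z)\,dz\neq0.
\end{equation}

For $w=12$ we take $\Theta=\sum_a\bar\chi(a)\{a/m,\infty\}$, and we are done.

For $w=18$ we choose the representatives $a$ to be multiples of $\ell$ and take
\[
\Theta=\sum_{a\bmod m}\bar\chi(a)\sum_{t=1}^{\ell-1}\omega(t)^{-8}\,\gamma_t\{a/m,\infty\},\qquad\gamma_t=\begin{pmatrix}1&0\\t&1\end{pmatrix}.
\]
This element has sign $\pm$. We have $\sum_tt^{-8}(tz+1)^{16}\equiv-\binom{16}8z^8$, so \eqref{birch} gives $\phi(\Theta)\equiv\binom{16}8m^{-8}\lambda_{18}(\chi)\not\equiv0$.

Let $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $tt'\equiv1\pmod\ell$. Then $(f|\gamma_t)(z)=\omega(t)^{16}(f|S)(z+t')$, and $f|S$ is a multiple of $\sum\overline{a_n(f)}e^{2\pi inz/\ell}$. Since $\overline{a_n(f)}=\omega(n)^{-16}a_n(f)$ for $\ell\nmid n$, the form $\sum_t\omega(t)^{-8}f|\gamma_t$ is a multiple of
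\[
\sum_{\ell\nmid n}a_n(f)\,\omega(n)^{-8}e^{2\pi inz/\ell}.
\]
Thus $\int_\Theta f(z)\,dz$ is a multiple of $L(f\otimes\omega^{-8},\chi,1)$, and \eqref{implies} applies.
\end{proof}

\section{Proof of Theorem \ref{criterion}}

Suppose that $\ell$ divides none of the three integers, and that $P\in E(K)$ has order $\ell$. Then $\ell\nmid d_K$, and no prime dividing $d_K$ is $1$ modulo $\ell$. Hence $\ell\nmid[K:\Q]$. Let $f$ belong to $\Delta_{12}$. By Proposition \ref{transfer} and Theorem \ref{kato}, the group $A_f(K)$ is finite. We write $h(E)$ for the stable Faltings height.

\begin{lemma}\label{atell}
Let $v\mid\ell$. Then $P$ is not in the formal group of a semistable model of $E$ above $v$, and $\langle P\rangle$ has a complement in $E[\ell]$ defined over $K_v$. Moreover,
\[h(E/\langle P\rangle)=h(E)+\tfrac12\log\ell.\]
\end{lemma}

\begin{proof}
The curve becomes semistable over an extension of $K_v$ with absolute ramification index at most $6<\ell-1$. The formal group has no torsion over this extension, so it does not contain $P$. The $\ell$-torsion of the formal group over $\overline K_v$ therefore has order exactly $\ell$. It does not depend on the extension chosen, so it is the required complement.

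It follows that $E\to E/\langle P\rangle$ is an isomorphism on formal groups at every place above $\ell$. The last assertion is then Faltings' isogeny formula \cite[Lemma 5]{faltings}.
\end{proof}

\begin{lemma}\label{nomu}
Let $v$ be a prime with $v(j(E))<0$, and write $E(\overline K_v)\simeq\overline K_v^\times/q^\Z$. Then $P\notin\mu_\ell$.
\end{lemma}

\begin{proof}
Suppose that $P\in\mu_\ell$, and let $p$ be the prime below $v$. By Lemma \ref{atell}, $p\ne\ell$. The Galois group of $K_v$ acts on $\mu_\ell\subset E$ by $\omega$ times a character of order at most $2$. Since it fixes $P$, we get $\Nv^2\equiv1\pmod\ell$. By hypothesis $v\nmid 2d_K$. So $p$ is odd and $v_p(q)\geq1$.

The point $x=(E,P)$ of $X_1(\ell)$ lies in the disc of Tate curves with marked point $P\in\mu_\ell$, whose centre is a cusp $c$. Since $A_f(K)$ is finite and $X_1(\ell)$ has a rational cusp, the Manin--Drinfeld theorem shows that $x-c$ has finite order in $A_f$. Identify $\C$ with $\C_p$ so that $e^{2\pi i/\ell}$ corresponds to $P$. Lemma \ref{integral} gives
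\[
q+\sum_{n\geq2}\frac{a_n(f)}nq^n=0.
\]
This is impossible, because $v_p(q^n/n)>v_p(q)$ for all $n\geq2$.
\end{proof}

\begin{lemma}\label{splits}
We have $K(E[\ell])=K(\mu_\ell)$.
\end{lemma}

\begin{proof}
Put $L=K(\mu_\ell)$ and $L'=K(E[\ell])$, and suppose that $L'\neq L$. The Galois action on $E[\ell]$ has the form $\left(\begin{smallmatrix}1&*\\0&\omega\end{smallmatrix}\right)$. So $L'/L$ is cyclic of degree $\ell$, and $\Gal(L/K)\simeq\F_\ell^\times$ acts on its Galois group by $\omega^{-1}$.

The extension $L'/L$ is unramified. Indeed, if $v\mid\ell$ or $v(j(E))<0$, then $E[\ell]$ splits over $K_v$ by Lemmas \ref{atell} and \ref{nomu}. At any other prime, inertia acts through a group of order dividing $24$.

We next find a Kummer generator. Let $g_{(a_1,a_2)}$ be the Siegel functions \cite[Ch.\ 2 and 3]{kl}. Up to an $\ell$th root of unity,
\[
\theta=\prod_{b=0}^{\ell-1}\left(\frac{g_{(1/\ell,b/\ell)}}{g_{(2/\ell,b/\ell)}}\right)^{12}
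=q^{6-18/\ell}\prod_{n\equiv\pm1\,(\ell)}(1-q^n)^{12}\prod_{n\equiv\pm2\,(\ell)}(1-q^n)^{-12}.
\]
The exponents satisfy the quadratic relations of Kubert and Lang. Hence $\theta$ is a function, defined over $\Q(\mu_\ell)$, of triples $(E,Q,P)$ where $Q,P$ is a basis of $E[\ell]$ with given Weil pairing. Replacing $Q$ by $Q+P$ corresponds to $z\mapsto z+1$, and so multiplies $\theta$ by a primitive $\ell$th root of unity. It follows that $\kappa=\theta(E,Q,P)^\ell$ lies in $L$ and that $L'=L(\kappa^{1/\ell})$.

Both $\theta$ and $\theta^{-1}$ are integral over $\Z[1/\ell][j]$. So $\kappa$ is a unit at the primes $v\nmid\ell$ with $v(j(E))\geq0$. Now let $v\nmid\ell$ and $v(j(E))<0$. The Siegel function of a nonzero $\ell$-torsion point in $q^a\mu_\ell$, with $0\le a<1$, has valuation $\frac12B_2(a)v(q)$, where $B_2$ is the second Bernoulli polynomial. By Lemma \ref{nomu}, each of the cosets $Q+\langle P\rangle$ and $2Q+\langle P\rangle$ meets each class $q^a\mu_\ell$ in $E[\ell]$ exactly once. The valuations cancel, and $\kappa$ is a unit at $v$ as well.

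By Kummer theory, the class of $\kappa$ in $L^\times/L^{\times\ell}$ lies in the $\omega^2$-eigenspace of $\Gal(L/K)$. Let $\sigma$ generate this group. It fixes every prime above $\ell$, so $\sigma\kappa/\kappa$ is a unit. Since $\omega^2(\sigma)\neq1$, we may replace $\kappa$ by this unit. Then $\bar\kappa/\kappa$ is a root of unity, because $L$ is abelian. Its class lies in both the $\omega$-eigenspace and the $\omega^2$-eigenspace, and is therefore trivial.

Let $V\subset L^\times/L^{\times\ell}$ be spanned by the conjugates of $\kappa$ over $\Q$. We have shown that every character in $V\otimes\overline\F_\ell$ has the form $\chi\omega^2$, with $\chi$ an even character of $\Gal(K/\Q)$. The extension $L(V^{1/\ell})/L$ is unramified, so its Galois group $\Hom(V,\mu_\ell)$ is a quotient of the class group of $L$. It contains $(\chi\omega)^{-1}$, so $B_{2,\chi}\equiv0$ by Theorem \ref{herbrand}. But $\zeta_{K^+}(-1)$ is the product of the $\ell$-integral numbers $-B_{2,\chi}/2$ over the even characters $\chi$. This contradicts the hypothesis.
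\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
By Lemma \ref{splits}, the Galois image in $\GL(E[\ell])$ has order prime to $\ell$. So $E[\ell]=\langle P\rangle\oplus C$ over $K$. On $E_1=E/C$, the image $P_1$ of $P$ is a $K$-rational point of order $\ell$, and $E_1/\langle P_1\rangle\simeq E$. Lemma \ref{atell}, applied to $(E_1,P_1)$, gives $h(E_1)=h(E)-\frac12\log\ell$. We can repeat this construction indefinitely, which is impossible because the stable Faltings height is bounded below.
\end{proof}

\section{Proof of Theorem \ref{tower}}

We may assume that $4\mid N$. In this section and in Section \ref{sec:nstower}, constants may depend on $N$. Put $N_1=N\varphi(N)$, and call a positive integer \emph{smooth} if it divides a power of $N_1$. For fixed $C$, there are $X^{o(1)}$ smooth integers up to $X^C$.

We need a version of Rohrlich's theorem \cite{rohrlich} that is polynomial in the level. Sharper results of this kind are in \cite{chinta,pt}. We include the short proof of the case we use.

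\begin{lemma}\label{effective}
There is a constant $C$ with the following property. Let $f$ be a newform of weight $2$ and level $M$ prime to $N$. Let $\chi$ be a primitive character whose conductor $m$ divides a power of $N$. If $m>M^C$, then $L(f,\chi,1)\neq0$.
\end{lemma}

\begin{proof}
The coefficient field of $f$ has degree at most $M^2$. The image of its absolute Galois group in $\prod_{p\mid N_1}\Z_p^\times$ has index $D\le M^2$. So the image contains every element congruent to $1$ modulo $R=N_1D$. By Theorem \ref{kato}, it is enough to show that the average of $L(f,\psi,1)$ over the characters $\psi=\chi^{1+Rb}$, $b\in\Z$, is nonzero.

The average of $\psi(n)$ is $\chi(n)$ on the subgroup $U=\ker\chi^R$ of $(\Z/m\Z)^\times$, and is zero elsewhere. The classes congruent to $1$ modulo $\gcd(m,N)$ form a cyclic subgroup of index dividing $\varphi(N)$. Since $\chi$ is primitive, it is faithful on this subgroup. It follows that $|U|\le\varphi(N)R$, and that every integer $n>1$ whose class lies in $U$ satisfies $n^{\varphi(N)}>m/R$.

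Take $Y=m^{3/2}$ in the formula
\[
L(f,\psi,1)=\sum_{n\geq1}\frac{a_n\psi(n)}ne^{-2\pi n/Y}+\epsilon\,\frac{\psi(M)\tau(\psi)^2}m\sum_{n\geq1}\frac{\overline{a_n\psi(n)}}ne^{-2\pi nY/(Mm^2)}.
\]
Here $\epsilon$ has absolute value $1$ and is independent of $\psi$, and $|a_n|/n\ll n^{-2/5}$. The average of the first sum is
\[
e^{-2\pi/Y}+O\Big(R\,(m/R)^{-2/(5\varphi(N))}+RY^{3/5}/m\Big).
\]
For the second term, write $\tau(\psi)^2=\sum_c\psi(c)S(1,c;m)$. The Kloosterman sums $S(1,c;m)$ are $O(m^{3/5})$, and for each $n$ at most $|U|$ values of $c$ survive the averaging. So the average of the second term is $O\big(Rm^{-2/5}(Mm^2/Y)^{3/5}\big)=O(RM^{3/5}m^{-1/10})$. Since $R\ll M^2$, the total error is less than $1/2$ when $C$ is large enough.
\end{proof}

\begin{proposition}\label{descent}
There are constants $\ell_0$ and $C$ with the following property. For every $X\geq\ell_0$ there is a power $Q\le X^C$ of $N$ such that, for all primes $\ell_0\le\ell\le X$, every non-cuspidal $\QN$-point of $X_1(\ell)$ or $\Xns$ is defined over $\Q(\mu_Q)$.
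\end{proposition}

\begin{proof}
By Theorem \ref{chen}, the Jacobian $J$ of either curve is isogenous to a product of varieties $A_f$ of level $\ell$ or $\ell^2$. By Lemma \ref{effective}, we can choose $Q$ so that $L(f,\chi,1)\neq0$ for all these $f$ and all characters $\chi$ of $\Gal(\QN/\Q)$ whose conductor does not divide $Q$. Let $x$ be a non-cuspidal $\QN$-point, and let $y$ be a conjugate of $x$ over $\Q(\mu_Q)$. By Theorem \ref{kato}, $x-y$ has finite order in $J$.

Fix a prime $n\geq11$ not dividing $N$, and take $\ell_0>nN$. Let $\sigma_n\in\Gal(\QN/\Q)$ be the Frobenius at $n$. Consider the divisor
\[
\big(T_n-\sigma_n-n\langle n\rangle\sigma_n^{-1}\big)(x-y),
\]
where $\langle n\rangle$ is the identity on $\Xns$. Its class has finite order, and by the Eichler--Shimura relation it reduces to zero at a prime above $n$. Since $n$ is odd and unramified, reduction is injective on torsion. So the divisor is principal. Its positive part has degree at most $2n+2$, while the gonality of both curves tends to infinity with $\ell$ \cite{abramovich}. For large $\ell_0$ the divisor is therefore zero, that is,
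\[
T_ny+\sigma_nx+n\,\langle n\rangle\sigma_n^{-1}x=T_nx+\sigma_ny+n\,\langle n\rangle\sigma_n^{-1}y.
\]
A positive definite integral quadratic form of rank at most $2$ represents a prime at most $12$ times. Applying this to the degree form on $\Hom(E,E')$ shows that every point has multiplicity at most $6$ in $T_nx$. If $x\neq y$, then $\langle n\rangle\sigma_n^{-1}x$ has multiplicity at least $n\geq11$ on the left and at most $7$ on the right. Hence $x=y$.
\end{proof}

\begin{lemma}\label{count}
Fix $C$, and let $Q\le X^C$ be a power of $N$. For each character $\chi$ of conductor dividing $Q$, let $\alpha(\chi)\in\Z[\chi]$. Suppose that $\alpha(\chi)^\sigma=\alpha(\chi^\sigma)$ and $|\alpha(\chi)|\le X^C$. Then at most $X^{1/2+o(1)}$ primes $\ell\le X$ divide the norm of some nonzero $\alpha(\chi)$.
\end{lemma}

\begin{proof}
The order $t$ of $\chi$ is smooth and at most $Q$, so it is enough to treat one value of $t$. We may assume that $\ell\nmid N_1$. Let $o(\ell)$ be the order of $\ell$ modulo $t$.

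There are at most $\varphi(N)t$ characters of order $t$. The product $A$ of the nonzero $\alpha(\chi)$ for these characters is a product of norms of integers of $\Q(\mu_t)$, and $\log|A|\ll t\log X$. If $\ell\mid A$, then $\ell^{o(\ell)}\mid A$. So $O(X^{1/2}\log X)$ primes with $o(\ell)\geq tX^{-1/2}$ divide $A$.

Put $e=\varphi(N_1)$. Since $\ell^e\equiv1\pmod{N_1}$ and $4\mid N_1$, the order of $\ell^e$ modulo $t$ is $t/\gcd(t,\ell^e-1)$. So if $o(\ell)<tX^{-1/2}$, then $\ell^e\equiv1$ modulo some divisor $t'>X^{1/2}$ of $t$. There are $X^{o(1)}$ choices of $t'$. Each confines $\ell$ to $O(1)$ classes modulo $t'$, and these contain $O(X^{1/2})$ integers up to $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tower}]
Let $Q$ be as in Proposition \ref{descent}, and put $K=\Q(\mu_Q)$. If $\ell_0\le\ell\le X$ is the order of a point over $\QN$, then it is the order of a point on an elliptic curve over $K$. So it is enough to count the primes allowed by Theorem \ref{criterion}.

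The convexity bound gives $\lambda_w(\chi)\ll m^{O(1)}$, where $m$ is the conductor of $\chi$. We can therefore apply Lemma \ref{count} to $\lambda_{12}(\chi)$. We also apply it to $6mB_{2,\chi}$, which is nonzero for even $\chi$. This accounts for the first two integers in Theorem \ref{criterion}.

If $\ell\nmid N$ divides the third, then some prime $p\mid N$ has smooth order $t\le X$ modulo $\ell$. Fix $p$ and $t$. If $t\le X^{1/2}$, there are $O(X^{1/2})$ such primes because $\ell\mid p^t-1$. If $t>X^{1/2}$, the same bound holds because $\ell\equiv1\pmod t$. Summing over the $X^{o(1)}$ pairs $(p,t)$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{nscriterion}}

Let $\ell\geq29$ with $\ell\equiv1\pmod4$, and let $W\subset\C_\ell$ be the ring of Witt vectors of $\overline\F_\ell$. We first describe the discs on which the points of $\Xns(K)$ lie.

Let $\overline E$ be a supersingular elliptic curve over $\overline\F_\ell$, with universal deformation ring $W[[t]]$. Since $\ell\equiv1\pmod4$, we have $j(\overline E)\neq1728$. We choose $t$ so that $j=t^3$ if $j(\overline E)=0$, and $j=j_0+t$ with $j_0\in W$ otherwise. We choose a coordinate $T$ on the formal group with $[\zeta](T)=\zeta T$ for $\zeta\in\mu_{\ell-1}\subset\Z_\ell$. The Hasse invariant has a simple zero at $\overline E$, so
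\begin{equation}\label{mult}
[\ell](T)=\ell TU_0+tT^\ell U_1+T^{\ell^2}U_2,\qquad U_i\in W[[t,T]]^\times.
\end{equation}
By Hensel's lemma there is a unit $Y\in W[[s,z]]$ with
\begin{equation}\label{hensel}
U_0+zY^{\ell-1}U_1+Y^{\ell^2-1}U_2=0,
\end{equation}
where the $U_i$ are evaluated at $(t,T)=(s^{\ell^2-\ell}z,\,sY)$.

Put $t=\ell u$, and let $\mathbb D$ be the open disc $v_\ell(u)>-1/(\ell+1)$. By \eqref{mult}, the nonzero $\ell$-torsion points over $\mathbb D$ are the sections
\[
P_s:\quad T=s\,Y(s,us^{\ell-1}),\qquad\text{where } s^{\ell^2-1}=\ell.
\]
Fix one such root $s_0$. The group law is additive to first order, so sending $P_s$ to the residue of $s/s_0$ identifies the $\ell$-torsion with $\F_{\ell^2}$. The Cartan subgroup $\F_{\ell^2}^\times$ then defines a morphism
\[\iota\colon\mathbb D\to\Xns.\]

\begin{lemma}\label{disc}
Let $x\in\Xns(K)$ be a non-cuspidal point with $j(x)\neq0,1728$. Then $j(x)$ reduces to a supersingular invariant, and $x=\iota(u)$ with $v_\ell(u)\geq0$ in the corresponding disc.
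\end{lemma}

\begin{proof}
Let $E/K$ represent $x$, and let $K_v$ be the closure of $K$ in $\C_\ell$. Suppose that $E[\ell]$ has a line defined over $K_v$, with character $\psi$. In the normalizer of a non-split Cartan subgroup, an element that preserves a line has scalar square. Hence $\psi^4=\omega^2$. Since $K_v/\Q_\ell$ is unramified, $\psi=\omega^a$ on inertia for some $a$. Then $4a\equiv2\pmod{\ell-1}$, which is impossible because $4\mid\ell-1$.

So $E$ has potentially supersingular reduction. Over an extension of $W[1/\ell]$ of degree at most $6$, it is the deformation with some parameter $t$, and $v_\ell(t)\in\frac13\Z\cup\{\infty\}$ by the choice of $t$. If $v_\ell(t)<\ell/(\ell+1)$, the Newton polygon of \eqref{mult} gives a canonical subgroup of order $\ell$, which is defined over $K_v$. Therefore $v_\ell(t)\geq1$.

Over this extension, Galois acts by $P_s\mapsto P_{\sigma s}$, that is, through a subgroup of $\F_{\ell^2}^\times$ of index at most $6$. This subgroup contains an element whose square is not scalar. That square lies in $\F_{\ell^2}^\times$ and in the Cartan subgroup of $x$. Both groups are its centralizer, so they are equal.
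\end{proof}

The completed local ring of the moduli problem $[\Gamma_1(\ell)]$ above $\overline E$ is
\[
R=W[[t,T]]/\big([\ell](T)/T\big).
\]
The next lemma is a form of Serre's passage from higher weight to weight two; compare \cite[\S8]{gross}.

\begin{lemma}\label{lift}
There is a $\C_\ell$-linear combination $\eta$ of the differentials $f\,dq/q$, with $f$ belonging to $\Delta_{18}$, whose expansion in $R$ is $T^{16}\Psi\,dt$ with $\Psi\in R^\times$.
\end{lemma}

\begin{proof}
Let $\mathcal X/W$ be the compactified moduli scheme for $[\Gamma_1(\ell)]$ with an auxiliary full level $3$ structure \cite{km}. It is regular, with special fibre $I+(\ell-1)Z$. Here $I$ is the Igusa curve, and $Z\simeq X(3)_{\overline\F_\ell}$ is the locus $P=0$. Let $\uo$ be the Hodge bundle and $\Omega$ the relative dualizing sheaf of $\mathcal X$.

The different of $R$ over $W[[t]]$ is generated by $[\ell]'(T)/T$, which is $\ell/T$ times a unit. So the Kodaira--Spencer isomorphism, rescaled by $\ell$, gives
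\[
\Omega\simeq\uo^2(-\text{cusps}-Z).
\]
Let a superscript $\epsilon$ denote the eigenspace on which the diamond operators act by $\omega^{16}\neq1$.

Since $I$ has multiplicity one, Raynaud's theorems apply \cite[\S9.5]{blr}: $\mathcal X$ is cohomologically flat, and $H^0(\Omega)$ is the cotangent space of the N\'eron model of the Jacobian. In particular, the diamond operators act trivially on $H^1(\Omega)$. They also act trivially on $H^1(I,\Omega_I)$. From $\Omega(-(\ell-1)Z)\simeq\Omega(I)$ and the sequence $0\to\Omega\to\Omega(I)\to\Omega_I\to0$, we get $H^1(\Omega(-(\ell-1)Z))^\epsilon=0$. So the restriction map
\[
H^0(\Omega)^\epsilon\to H^0\big(\Omega|_{(\ell-1)Z}\big)^\epsilon
\]
is surjective.

The conormal bundle of $Z$ is $\uo$. So $\Omega|_{(\ell-1)Z}$ has a filtration with quotients $\uo^{2+i}(-\text{cusps})|_Z$ for $1\le i\le\ell-1$, and $\langle d\rangle$ acts on the $i$th quotient by $d^i$. The target of the restriction map is thus the space of mod $\ell$ cusp forms of weight $18$ and level $3$. We take invariants under $\GL_2(\F_3)$, whose order is prime to $\ell$. This gives a form $g$ of weight $2$ on $\Gamma_1(\ell)$ that maps to $\Delta_{18}$.

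On $q$-expansions at $P=\zeta_\ell$, the map is $g\mapsto g/(\zeta_\ell-1)^{16}$ modulo $\zeta_\ell-1$. So it commutes with the $T_n$ for $3\nmid n$, including $T_\ell$. These operators preserve $H^0(\Omega)$ by the N\'eron property. After applying an idempotent, we may assume that $g$ is a combination of newforms congruent to $\Delta_{18}$ at all $n$ prime to $3$. Such newforms belong to $\Delta_{18}$, as they have the same mod $\ell$ Galois representation.

In $R$, the divisor $Z$ is $T=0$. Hence $g=T^{16}\Psi$, where the residue of $\Psi$ is, up to a unit, the value of $\Delta_{18}$ at $\overline E$. This value is nonzero because $j(\overline E)\neq1728$.
\end{proof}

We now pass from $X_1(\ell)$ to $\Xns$. Fix a non-square $\nu_0\in\F_\ell$. Given $(E,\mathcal C)$, choose $\alpha\in\mathcal C$ with $\alpha^2=\nu_0$; it is unique up to sign. Define a quadratic form $Q$ on $E[\ell]$ through the Weil pairing, by $e_\ell(P,\alpha P)=\zeta_\ell^{Q(P)}$. Then
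\[
\xi(E,\mathcal C)=\sum_{0\neq P\in E[\ell]}\omega(Q(P))^{-8}\,\eta(E,P)
\]
is a holomorphic differential on $\Xns$ over $\C_\ell$.

An isogeny of prime degree $n\ne\ell$ multiplies $Q$ by $\pm n$. So the summand of $\xi$ coming from $f$ has $T_n$-eigenvalue $\omega(n)^{-8}a_n(f)$. By Theorem \ref{chen}, $\xi$ comes from a quotient $A$ of the Jacobian of $\Xns$ that is isogenous over $\Q$ to a product of varieties $A_{f\otimes\omega^{-8}}$, with $f$ belonging to $\Delta_{18}$.

\begin{lemma}\label{nine}
A primitive of $\iota^*\xi$ takes each value at most $9$ times on the disc $v_\ell(u)\geq0$.
\end{lemma}

\begin{proof}
By \eqref{mult}, we have $\ell=T^{\ell-1}T'$ in $R$, where $T$ and $T'$ generate the maximal ideal. Differentiating $[\ell](T)=0$ shows that $dt$ is $\ell T^{-\ell}dT$ times a unit. Hence $\eta/\ell$ is $T^{17-\ell}\,dT/T$ times an invertible power series in $T$ and $\ell/T^{\ell-1}$. Since $\eta$ has character $\omega^{16}$, its Laurent expansion has the form
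\[
\frac\eta\ell=\sum_{i\in\Z}c_iT^{e_i}\frac{dT}T,\qquad e_i=16+i(\ell-1).
\]
Here $c_i\in W$, $c_{-1}\in W^\times$, and $c_{-1-n}\in\ell^nW$ for $n\geq1$.

On $\mathbb D$, the form $Q$ is a constant multiple of the norm of $\F_{\ell^2}$. So $\omega(Q(P_s))$ is a constant multiple of $s^{\ell+1}$. Up to a nonzero factor, a primitive of $\iota^*\xi$ is therefore
\[
\Phi(u)=\frac1{\ell^2-1}\sum_{s^{\ell^2-1}=\ell}s^{-8(\ell+1)}\sum_ic_is^{e_i}\,\frac{Y(s,us^{\ell-1})^{e_i}-Y(s,0)^{e_i}}{e_i}.
\]
Write
\[
\frac{Y(s,z)^{e_i}-Y(s,0)^{e_i}}{e_i}=\sum_{a\geq0,\ b\geq1}d_{i,a,b}\,s^az^b.
\]
Clearly $e_id_{i,a,b}\in W$. Differentiating in $z$ shows that also $b\,d_{i,a,b}\in W$. After summing over $s$, we see that $\Phi$ is the sum of the terms $c_id_{i,a,b}\,\ell^ku^b$ for which
\begin{equation}\label{exponents}
(i+b-8)(\ell-1)+a=k(\ell^2-1),\qquad k\in\Z.
\end{equation}
In particular, $k(\ell+1)\geq i+b-8$. Put $\nu=\min(v_\ell(e_i),v_\ell(b))$, so that $v_\ell(d_{i,a,b})\geq-\nu$. There are three cases.
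\begin{itemize}
\item Let $i=-1-n$ with $n\geq1$. The coefficient has valuation at least $n-(n+8)/(\ell+1)-v_\ell(e_i)$. We have $e_i\equiv17+n\pmod\ell$, so $v_\ell(e_i)=0$ for $n<12$. In general $|e_i|<(n+1)\ell$. So the valuation is positive.
\item Let $i\geq-1$ and $\nu\geq1$. Then $i\equiv16\pmod\ell$, so $i\geq16$. Also $b\geq\ell^\nu$. Thus $k(\ell+1)\geq\ell^\nu+8$, which forces $k>\nu$. Again the valuation is positive.
\item Let $i\geq-1$ and $\nu=0$. Then $k\geq0$, so the coefficient is integral, and it can be a unit only if $k=0$. In that case \eqref{exponents} gives $b\le9$, with equality only for $i=-1$ and $a=0$.
\end{itemize}
So $\Phi$ has integral coefficients, and its reduction is a polynomial of degree at most $9$. The coefficient of $u^9$ in this polynomial is $c_{-1}d_{-1,0,9}$.

At $s=0$, equation \eqref{hensel} reads $U_0Y+U_1zY^\ell+U_2Y^{\ell^2}=0$, with constants $U_i\in W^\times$. Modulo $(\ell,z^\ell)$ the series $Y^\ell$ is constant. Hence $Y(0,z)\equiv y_0(1+y_1z)$ modulo $(\ell,z^\ell)$, with $y_0,y_1\in W^\times$. Since $e_{-1}=17-\ell$,
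\[
d_{-1,0,9}\equiv\frac1{17}\binom{17}9y_0^{17-\ell}y_1^9\not\equiv0.
\]
The reduction of $\Phi$ therefore has degree exactly $9$, and the Weierstrass preparation theorem gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nscriterion}]
We may assume that $j(E)\neq0,1728$. Let $x\in\Xns(K)$ be a point given by $E$. By Lemma \ref{disc}, the reduction of $j(E)$ is supersingular, so it lies in $\F_{\ell^2}$. Since $\Sigma$ is contained in the decomposition group, the conjugates $\sigma j(E)$ with $\sigma\in\Sigma$ have at most two different reductions.

Fix one of these reductions, and let $\iota$, $\xi$ and $A$ be as above. By Lemma \ref{disc}, each corresponding conjugate $\sigma x$ has the form $\iota(u_\sigma)$ with $v_\ell(u_\sigma)\geq0$. By Proposition \ref{transfer} and Theorem \ref{kato}, $\Sigma$ acts trivially on $A(K)\otimes\Q$. So the difference of any two of these conjugates has finite order in $A$. By Lemma \ref{integral}, a primitive of $\iota^*\xi$ takes the same value at all the $u_\sigma$. By Lemma \ref{nine} there are at most $9$ of them, and so at most $18$ conjugates in all.
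\end{proof}

\section{Proof of Theorem \ref{nstower}}\label{sec:nstower}

We may again assume that $4\mid N$. By Rohrlich's theorem in weight $18$ (see \cite[Theorem 13.5]{kato}), only finitely many characters $\chi$ of $\Gal(\QN/\Q)$ have $\lambda_{18}(\chi)=0$. Let $Q_0$ be a power of $N$ divisible by all their conductors, and put $B_N=18\varphi(Q_0)$.

Take $Q$ as in Proposition \ref{descent}, with $Q_0\mid Q$, and put $K=\Q(\mu_Q)$. By Lemma \ref{count}, all but $X^{1/2+o(1)}$ primes $\ell\le X$ divide the norm of no nonzero $\lambda_{18}(\chi)$ with conductor dividing $Q$. Let $\ell\geq\max(\ell_0,29)$ be such a prime with $\ell\equiv1\pmod 4$, and let $E/\QN$ be non-split at $\ell$. We may assume that $j(E)\ne0,1728$.

By Proposition \ref{descent}, there is a curve over $K$ with the same $j$-invariant that is non-split at $\ell$. Let $D\subseteq\Gal(K/\Q)$ be the decomposition group of $\ell$. Theorem \ref{nscriterion} applies to $\Sigma=D\cap\Gal(K/\Q(\mu_{Q_0}))$, which has index at most $\varphi(Q_0)$ in $D$. So the orbit of $j(E)$ under $D$ has at most $B_N$ elements. The size of this orbit is the residue degree of $\ell$ in $\Q(j(E))$, which proves (1).

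For (2), put $e=\varphi(N)\cdot B_N!$. For $\ell$ as in (1), $j(E)$ is fixed by
\[\ell^e\in\prod_{p\mid N}\Z_p^\times=\Gal(\QN/\Q).\]
Since $\ell^e\equiv1\pmod N$, the fixed field of $\ell^e$ is $\Q(\mu_m)$, where $m$ is the largest divisor of $\ell^e-1$ that divides a power of $N$. By Dirichlet's theorem, the density of the primes $\ell$ with $m\nmid N^k$ tends to $0$ as $k\to\infty$. So we may take $K_\delta=\Q(\mu_{N^k})$ with $k$ large. \qed

\section{Examples}

We illustrate Theorem \ref{criterion} with three fields. With a suitable sign for $\Omega_{12}^+$, the integers $I^+(0,\infty;z^n)$ attached to $\Delta$ for $n=0,2,\dots,10$ are
\[
22680,\quad-9674,\quad6219,\quad-6219,\quad9674,\quad-22680;
\]
see \cite{manin}. If $\gamma\in\SL_2(\Z)$ has bottom row $(c,d)$, it follows that $I^+(\gamma0,\gamma\infty;1)=630\,M(c,d)$, where
\[
M(c,d)=36(d^{10}-c^{10})-691\,c^2d^2(d^2-c^2)^3.
\]
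Together with \eqref{birch}, this computes $\lambda_{12}(\chi)$ for even $\chi$ from continued fractions.

For $K=\Q$ the three integers in Theorem \ref{criterion} are, up to sign, $22680=2^3\cdot3^4\cdot5\cdot7$, $1$ and $6$. We recover Mazur's theorem for all primes $\ell\geq13$ other than $691$.

For $K=\Q(\zeta_7)^+$ there is an elliptic curve with a point of order $13$ \cite{najman}. Here $\zeta_K(-1)=-1/21$ and the third integer is $504\cdot336$. So $13$ must divide the first integer. To check this, note that the continued fractions of $1/7$, $2/7$ and $3/7$ contribute, apart from a common term,
\[
M(7,1)\equiv3,\qquad M(3,1)+M(7,3)\equiv6,\qquad M(2,1)+M(7,2)\equiv7\pmod{13}.
\]
One of the cubic characters modulo $7$ takes the values $1,9,3$ modulo $13$ at $1,2,3$. Indeed $3+9\cdot6+3\cdot7=78\equiv0\pmod{13}$.

For $K=\Q(\sqrt5,\zeta_7+\zeta_7^{-1})$ there is an elliptic curve with $j=-7\cdot11^3$ and a point of order $37$ \cite{vanhoeij}. Its $j$-invariant is integral, so Lemma \ref{nomu} holds trivially throughout its isogeny class. The rest of the proof then forces $37$ to divide the second integer. Indeed $\zeta_K(-1)=296/105$, and $296=8\cdot37$.

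\begin{thebibliography}{99}

\bibitem{abramovich} D. Abramovich, \emph{A linear lower bound on the gonality of modular curves}, Int. Math. Res. Not. (1996), 1005--1011.

\bibitem{as} A. Ash and G. Stevens, \emph{Modular forms in characteristic $\ell$ and special values of their $L$-functions}, Duke Math. J. 53 (1986), 849--868.

\bibitem{blr} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem{bn} P. Bruin and F. Najman, \emph{A criterion to rule out torsion groups for elliptic curves over number fields}, Res. Number Theory 2 (2016).

\bibitem{chen} I. Chen, \emph{The Jacobians of non-split Cartan modular curves}, Proc. London Math. Soc. 77 (1998), 1--38.

\bibitem{chinta} G. Chinta, \emph{Analytic ranks of elliptic curves over cyclotomic fields}, J. Reine Angew. Math. 544 (2002), 13--24.

\bibitem{chou} M. Chou, \emph{Torsion of rational elliptic curves over the maximal abelian extension of $\Q$}, Pacific J. Math. 302 (2019), 481--509.

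\bibitem{cdkn} M. Chou, H. B. Daniels, I. Krijan and F. Najman, \emph{Torsion groups of elliptic curves over the $\Z_p$-extensions of $\Q$}, New York J. Math. 27 (2021), 99--123.

\bibitem{dse} B. de Smit and B. Edixhoven, \emph{Sur un r\'esultat d'Imin Chen}, Math. Res. Lett. 7 (2000), 147--153.

\bibitem{edixhoven} B. Edixhoven, \emph{The weight in Serre's conjectures on modular forms}, Invent. Math. 109 (1992), 563--594.

\bibitem{faltings} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983), 349--366.

\bibitem{gross} B. H. Gross, \emph{A tameness criterion for Galois representations associated to modular forms (mod $p$)}, Duke Math. J. 61 (1990), 445--517.

\bibitem{horie} K. Horie, \emph{Ideal class groups of Iwasawa-theoretical abelian extensions over the rational field}, J. London Math. Soc. 66 (2002), 257--275.

\bibitem{kamienny} S. Kamienny, \emph{On the torsion subgroups of elliptic curves over totally real fields}, Invent. Math. 83 (1986), 545--551.

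\bibitem{kato} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004), 117--290.

\bibitem{krzb} E. Katz, J. Rabinoff and D. Zureick-Brown, \emph{Uniform bounds for the number of rational points on curves of small Mordell--Weil rank}, Duke Math. J. 165 (2016), 3189--3240.

\bibitem{km} N. M. Katz and B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Princeton University Press, 1985.

\bibitem{kl} D. S. Kubert and S. Lang, \emph{Modular units}, Springer, 1981.

\bibitem{manin} Yu. I. Manin, \emph{Periods of parabolic forms and $p$-adic Hecke series}, Math. USSR-Sb. 21 (1973), 371--393.

\bibitem{mazur1} B. Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES 47 (1977), 33--186.

\bibitem{mazur2} B. Mazur, \emph{Rational isogenies of prime degree}, Invent. Math. 44 (1978), 129--162.

\bibitem{merel} L. Merel, \emph{Bornes pour la torsion des courbes elliptiques sur les corps de nombres}, Invent. Math. 124 (1996), 437--449.

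\bibitem{merel2} L. Merel, \emph{Sur la nature non-cyclotomique des points d'ordre premier des courbes elliptiques}, Duke Math. J. 110 (2001), 81--119.

\bibitem{najman} F. Najman, \emph{Torsion of rational elliptic curves over cubic fields and sporadic points on $X_1(n)$}, Math. Res. Lett. 23 (2016), 245--272.

\bibitem{oy} Y. Ozeki and M. Yoshida, \emph{Local decomposition of torsion on abelian varieties and its global applications}, arXiv:2611.38445.

\bibitem{pt} V. Pa\c{s}ol and G. C. \c{T}urca\c{s}, \emph{Central nonvanishing of Dirichlet twists and stabilization in cyclotomic towers}, arXiv:2612.41574.

\bibitem{ribet} K. A. Ribet, \emph{Torsion points of abelian varieties in cyclotomic extensions}, Enseign. Math. 27 (1981), 315--319.

\bibitem{rohrlich} D. E. Rohrlich, \emph{On $L$-functions of elliptic curves and cyclotomic towers}, Invent. Math. 75 (1984), 409--423.

\bibitem{shimura} G. Shimura, \emph{On the periods of modular forms}, Math. Ann. 229 (1977), 211--221.

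\bibitem{sd} H. P. F. Swinnerton-Dyer, \emph{On $\ell$-adic representations and congruences for coefficients of modular forms}, Lecture Notes in Math. 350, Springer, 1973, 1--55.

\bibitem{vanhoeij} M. van Hoeij, \emph{Low degree places on the modular curve $X_1(N)$}, arXiv:1202.4355.

\bibitem{washington} L. C. Washington, \emph{Introduction to cyclotomic fields}, 2nd ed., Springer, 1997.

\bibitem{xy} S. Xu and H. Yuan, \emph{Torsion growth of rational elliptic curves over $\Z_p$-extensions of quadratic fields}, arXiv:2607.17303.

\bibitem{yap} J. W. Yap, \emph{A new proof of Merel's uniform boundedness theorem}, arXiv:2611.39721.

\end{thebibliography}
\end{document}
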